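\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\HH{\mathbb{H}}
\newcommand\gam{\Gamma}
\newcommand\LL{\mathcal{L}}
\newcommand\BB{\mathcal{B}}
\DeclareMathOperator\hl{hl}
\DeclareMathOperator\foot{foot}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title[Right-angled Artin groups of optimal dimension]{Right-angled Artin groups of optimal dimension and closed hyperbolic manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed hyperbolic $3$--manifold. We prove that a finite index subgroup of $\pi_1(M)$ embeds in the right-angled Artin group on a $3$--colorable graph, acts freely on a product of three trees, and is the fundamental group of a compact nonpositively curved cube complex of dimension three. In each statement the number three is optimal. The same holds, with $n$ in place of three, for closed arithmetic hyperbolic $n$--manifolds of simplest type.
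\end{abstract}

\maketitle

\section{Introduction}
The right-angled Artin group $A(\gam)$ on a finite simplicial graph $\gam$ has a generator for each vertex and a commutation relation for each edge. Its \emph{dimension} is the size of a largest clique of $\gam$. This number equals the cohomological dimension of $A(\gam)$, and is at most the chromatic number of $\gam$.

The fundamental group of a closed hyperbolic $3$--manifold virtually embeds in a right-angled Artin group, by work of Kahn--Markovic, Bergeron--Wise, Haglund--Wise and Agol~\cite{KM,BW,HW,Agol}. Bergeron--Haglund--Wise~\cite{BHW} proved the same for closed arithmetic hyperbolic manifolds of simplest type. These proofs start from a large supply of immersed hypersurfaces, and the dimension of the target is governed by how many of them pairwise cross. In the opposite direction, Koberda~\cite{Koberda} recently showed that graphs of girth at least five never suffice for a finite volume hyperbolic $3$--manifold. For a closed $n$--manifold, cohomological dimension forces the target to have dimension at least $n$.

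We will show that this last bound is attained:

\begin{thm}\label{thm:main}
Let $M$ be a closed hyperbolic $n$--manifold, and suppose that $n=3$ or that $M$ is arithmetic of simplest type. Then $\pi_1(M)$ has a finite index subgroup which:
\begin{enumerate}
\item embeds in $A(\gam)$ for a finite $n$--colorable graph $\gam$;
\item acts freely on a product of $n$ simplicial trees, with orbit maps that are quasi-isometric embeddings;
\item is the fundamental group of a compact special cube complex of dimension at most $n$.
\end{enumerate}
\end{thm}

In dimension three, this has the following topological form.

\begin{cor}\label{cor:cover}
Every closed hyperbolic $3$--manifold has a finite cover which is homotopy equivalent to a compact nonpositively curved cube complex of dimension three. The cover can be chosen to contain three embedded, possibly disconnected, incompressible surfaces such that no essential loop can be homotoped off each of them.
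\end{cor}

Agol has asked whether hyperbolic $3$--manifolds have finite covers \emph{homeomorphic} to nonpositively curved cube complexes, and proposed arithmetic manifolds with a geodesic surface as a test case~\cite[Question 5.4]{DHM}. A cover is necessary there, by a theorem of Li~\cite{Li}. Corollary~\ref{cor:cover} answers the question up to homotopy equivalence for all closed manifolds. We do not obtain a homeomorphism, and we do not treat cusped manifolds. Part (2) of Theorem~\ref{thm:main} is an equivariant version, for these groups, of the theorem of Buyalo--Dranishnikov--Schroeder~\cite{BDS} that a hyperbolic group with $(n-1)$--dimensional boundary quasi-isometrically embeds in a product of $n$ trees. Our trees are not claimed to be locally finite.

Theorem~\ref{thm:main} comes from a general criterion. By a \emph{cubulation} of a group we mean a free cocompact action on a CAT(0) cube complex.

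\begin{thm}\label{thm:criterion}
Let $X_1,\dots,X_n$ be cubulations of a torsion-free hyperbolic group $G$. Suppose that whenever $h_i$ is a hyperplane of $X_i$ for each $i$, the limit sets of $h_1,\dots,h_n$ have at most one point in common. Then $G$ has a finite index subgroup satisfying (1), (2) and (3).
\end{thm}

The dimensions of the $X_i$ play no role: each cubulation is traded for a single tree. For arithmetic manifolds the hypothesis follows from a congruence condition. For general $3$--manifolds we arrange it by randomizing the Kahn--Markovic construction.

\section{Reduction to a single tree and the arithmetic case}

Throughout, $G$ is a torsion-free hyperbolic group. We use standard facts about cube complexes and quasiconvex subgroups freely. The first theorem below combines results of Agol~\cite{Agol}, Haglund--Wise~\cite{HW} and Minasyan~\cite{Minasyan}. The second is a case of the criterion of Bergeron--Wise~\cite{BW}.

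\begin{thm}\label{thm:special}
If $X$ is a cubulation of $G$, then $X/G$ has a special finite cover. The fundamental group of this cover embeds in the right-angled Artin group on the crossing graph of its hyperplanes. Every product of finitely many quasiconvex subgroups of $G$ is closed in the profinite topology.
\end{thm}

\begin{thm}\label{thm:bw}
Let $G$ be the fundamental group of a closed hyperbolic $n$--manifold. Let $\mathcal S$ be a $G$--invariant family of topological $(n-2)$--spheres in $\partial\HH^n$, each the limit set of a quasiconvex subgroup. If any two points of $\partial \HH^n$ are separated by a member of $\mathcal S$, then $G$ has a cubulation in which the limit set of every hyperplane belongs to $\mathcal S$.
\end{thm}

Write $\partial^2G$ for the space of pairs of distinct points of $\partial G$. For a cubulation $X$, let $\LL(X)\subseteq\partial^2G$ consist of the pairs which lie in the limit set of a single hyperplane. This set is $G$--invariant, and it is closed by local finiteness. The hypothesis of Theorem~\ref{thm:criterion} says that $\bigcap_i\LL(X_i)=\varnothing$. We will prove the following in Section~\ref{sec:tree}.

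\begin{prop}\label{prop:tree}
Let $X$ be a cubulation of $G$, and let $\LL\subseteq\partial^2G$ be closed, $G$--invariant and disjoint from $\LL(X)$. Then a finite index subgroup of $G$ acts cocompactly and without inversions on a tree, with quasiconvex edge stabilizers, so that the fixed pairs of all nontrivial elliptic elements lie in a closed $G$--invariant set $\LL'$ disjoint from $\LL$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Begin with $\LL_i=\LL(X_i)$. For $i=1,\dots,n$ in turn, apply Proposition~\ref{prop:tree} to $X_i$ and $\LL=\bigcap_{j\neq i}\LL_j$. Call the resulting tree $T_i$, and replace $\LL_i$ by $\LL'$. Each step preserves the condition $\bigcap_j\LL_j=\varnothing$, which is what the next step requires. At the end, a finite index subgroup $G_0$ acts on all of the trees, and no nontrivial element is elliptic in all of them.

Pass to minimal subtrees and choose vertices $o_i\in T_i$. Each edge of $T_i$ partitions $G_0$ according to the side on which $go_i$ lies. These walls fall into finitely many orbits and have quasiconvex stabilizers, so $G_0$ acts cocompactly on the dual cube complex $Y$; see~\cite{Sageev,HrW}. There is a vertex $y\in Y$ with
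\[d_Y(y,gy)=\sum_i d_{T_i}(o_i,go_i)\qquad(g\in G_0).\]
An element fixing a point of $Y$ is therefore elliptic in each $T_i$, and so $Y$ is a cubulation of $G_0$. The displayed formula now gives (2). Two walls coming from the same tree do not cross, so the index $i$ is a proper coloring of the crossing graph of every cover of $Y/G_0$. Theorem~\ref{thm:special} gives (1) and (3).
\end{proof}

For arithmetic manifolds, the cubulations are easy to find.

\begin{lemma}\label{lem:arithmetic}
If $M$ is a closed arithmetic hyperbolic $n$--manifold of simplest type, then a finite index subgroup $G\leq\pi_1(M)$ satisfies the hypothesis of Theorem~\ref{thm:criterion}.
\end{lemma}
\begin{proof}
By definition, $\pi_1(M)$ is commensurable with $\mathrm O(q,\mathcal O_k)$, where $k\subset\R$ is a totally real number field and $q$ is a form on $k^{n+1}$ of signature $(n,1)$ whose other conjugates are definite. Fix a nonzero prime ideal $\mathfrak p$, and choose $G$ to consist of matrices congruent to the identity modulo $\mathfrak p$. Each $v\in\mathcal O_k^{n+1}$ with $q(v)>0$ defines a hyperplane $v^\perp\subset\HH^n$ whose stabilizer acts cocompactly on it; see~\cite{BHW}.

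For $1\leq i\leq n$, the set of vectors congruent modulo $\mathfrak p$ to the standard basis vector $e_i$ is $G$--invariant, and is dense in real projective space. Theorem~\ref{thm:bw} turns the corresponding hyperplanes into a cubulation $X_i$. If $v_i\equiv e_i$ for each $i$, then $v_1,\dots,v_n$ are linearly independent. Their orthogonal complement in $\R^{n+1}$ is a line, which represents at most one point of $\partial\HH^n$.
\end{proof}

\section{Trees from orderings of hyperplanes}\label{sec:tree}

We now prove Proposition~\ref{prop:tree}. In this section a \emph{path} is a finite combinatorial geodesic in $X$, so that it crosses each hyperplane at most once. Let $\BB$ be the set of paths contained in bi-infinite combinatorial geodesics whose pairs of endpoints lie in $\LL$.

Let $\mathcal H$ be the set of hyperplanes. We measure distance in $\mathcal H$ in Hagen's contact graph~\cite{Hagen}, where two hyperplanes are adjacent if their carriers meet, and we write $B(h,r)$ for the closed ball. We will use the following observation twice: the union of the carriers of the hyperplanes in $B(h,r)$ is connected, and its edges are dual to hyperplanes in $B(h,r+1)$.

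A set or a function is \emph{periodic} if it is invariant under a finite index subgroup of $G$. Separability enters through the next two lemmas.

\begin{lemma}\label{lem:sparse}
There are an integer $C$ and a partition $\mathcal H=O_1\sqcup\dots\sqcup O_k$ into periodic sets such that, for every $j$, each path in $\BB$ of length $C$ crosses a hyperplane at distance greater than $3$ from $O_j$.
\end{lemma}
\begin{proof}
We first find $C$ so that the first and last hyperplanes $h,h'$ crossed by any path in $\BB$ of length $C$ satisfy $d(h,h')>6$. If there were no such $C$, then arbitrarily long paths in $\BB$ would have their endpoints joined by at most seven geodesics, each lying in a carrier. Since polygons are thin and carriers are convex, arbitrarily long paths in $\BB$ would then lie uniformly close to single hyperplanes. Translating their midpoints into a compact set and taking a limit gives a member of $\LL\cap\LL(X)$, a contradiction.

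There are finitely many $G$--orbits of such pairs $(h,h')$. For each representative, the set $\{g: d(h,gh')\leq6\}$ omits the identity. The stabilizer of a hyperplane has finitely many orbits on its neighbors, so this set is a finite union of translates of products of hyperplane stabilizers. By Theorem~\ref{thm:special}, some finite index normal subgroup $G_1$ misses all of these sets. No $G_1$--orbit in $\mathcal H$ can come within $3$ of both $h$ and $h'$, and we let the $O_j$ be these orbits.
\end{proof}

\begin{lemma}\label{lem:color}
Let $O\subseteq\mathcal H$ be periodic and let $D\geq1$. There is a periodic function $\kappa\colon X^{(0)}\to\N$ such that, for vertices $x,y$ at distance at most $D$, we have $\kappa(x)=\kappa(y)$ if and only if no hyperplane in $O$ separates $x$ from $y$.
\end{lemma}
\begin{proof}
Let $[x]$ be the set of vertices not separated from $x$ by any member of $O$. These classes are convex and are permuted by a finite index subgroup $G_1$. The stabilizer of a class acts cocompactly on it, so it is quasiconvex and hence separable. There are finitely many $G_1$--orbits of pairs $x,y$ at distance at most $D$. We may therefore choose a finite index normal subgroup $G_2\leq G_1$ so that, for all such pairs, $[x]$ and $[y]$ lie in the same $G_2$--orbit only if they are equal. Let $\kappa(x)$ record the $G_2$--orbit of $[x]$.
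\end{proof}

Let $f$ be a periodic function from $\mathcal H$ to a totally ordered set. A path is \emph{$(f,r)$--trapped at level $c$} if, for every hyperplane $h$ that it crosses, $f$ takes both a value $\leq c$ and a value $\geq c$ on $B(h,r)$. We say that $f$ \emph{$r$--controls} a set of paths if the members which are $(f,r)$--trapped at some level have bounded length.

The main point is that the radius of control can be nearly doubled, at the price of passing to a deeper subgroup. The use of the first differing coordinate is in the spirit of the Erd\H{o}s--Hajnal stepping-up lemma in Ramsey theory~\cite{EHR}.

\begin{lemma}\label{lem:double}
Let $\mathcal A$ be a set of paths closed under taking subpaths, and let $r\geq2$. If some periodic function $r$--controls $\mathcal A$, then some periodic function $(2r-1)$--controls $\mathcal A$.
\end{lemma}
\begin{proof}
Suppose that the $(f,r)$--trapped paths in $\mathcal A$ have length at most $D$. Put $f^+(h)=\max_{B(h,r)}f$. List the orbits $E_1,\dots,E_m\subseteq \mathcal H$ of a finite index subgroup preserving $f$, so that $f^+(E_1)\leq\dots\leq f^+(E_m)$. We say that members of $E_j$ have \emph{index} $j$.

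\smallskip
\noindent$(*)$ \emph{Suppose that every hyperplane crossed by a path in $\mathcal A$ has index at least $j$, and lies within $2r$ of a hyperplane of index at most $j$. Then the path has length at most $D$.}
\smallskip

Indeed, let $h$ be crossed by the path and let $h'$ be the nearby hyperplane. Then $f^+(h)\geq f^+(E_j)$, while $f\leq f^+(h')\leq f^+(E_j)$ on the nonempty set $B(h,r)\cap B(h',r)$. So the path is $(f,r)$--trapped at level $f^+(E_j)$.

Let $\kappa_j$ be given by Lemma~\ref{lem:color} for $E_j$ and $D+2$. Order $\N^m$ lexicographically, put $F=(\kappa_1,\dots,\kappa_m)$, and let $f'(h)$ be the minimum of $F$ on the vertices of the carrier of $h$. This is a periodic function. Let $\alpha\in\mathcal A$ be $(f',2r-1)$--trapped at level $c=(c_1,\dots,c_m)$. For a vertex $x$, let $\mu(x)$ be the least $j$ with $\kappa_j(x)\neq c_j$, with $\mu(x)=m$ if $F(x)=c$.

Suppose that $x$ is an endpoint of an edge of $\alpha$ dual to $h$. We claim that $B(h,2r)$ contains a hyperplane of index at most $\mu(x)$. This is clear if $\mu(x)=m$. If it fails and $\mu(x)<m$, then $\kappa_1,\dots,\kappa_{\mu(x)}$ are constant on the union of the carriers of $B(h,2r-1)$. Thus $F$ stays strictly on one side of $c$ there, contrary to $\alpha$ being trapped.

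Let $\alpha_j$ be the set of vertices of $\alpha$ with $\mu\geq j$. We show inductively that $\alpha_j$ is a subpath, possibly empty, beginning with $\alpha_1=\alpha$. If $\alpha_j$ is a subpath, then $\kappa_1,\dots,\kappa_{j-1}$ are constant on it, so it crosses only hyperplanes of index at least $j$. By the claim and $(*)$, a maximal run of vertices of $\alpha_j$ with $\mu=j$ has at most $D+1$ vertices.

Suppose that $j<m$ and that such a run is flanked by vertices $x,y\in\alpha_{j+1}$. Then $d(x,y)\leq D+2$ and $\kappa_j(x)=\kappa_j(y)=c_j$. Since $\kappa_j\neq c_j$ on the run, $\alpha$ crosses a member of $E_j$ between $x$ and $y$. This hyperplane separates $x$ from $y$, contradicting the choice of $\kappa_j$.

Hence $\alpha_{j+1}$ is obtained by removing at most $D+1$ vertices from each end of $\alpha_j$. Since $\alpha_m$ is a single run, $\alpha$ has at most $2m(D+1)$ vertices.
\end{proof}

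We can now admit the families $O_j$ one at a time. Each of them uses up a bounded amount of radius, which Lemma~\ref{lem:double} restores.

\begin{lemma}\label{lem:control}
Some periodic function $2$--controls $\BB$.
\end{lemma}
\begin{proof}
Take $C$ and $O_1,\dots,O_k$ from Lemma~\ref{lem:sparse}. Let $\BB_j$ consist of the paths in $\BB$ crossing only hyperplanes in $O_1\cup\dots\cup O_j$, so that $\BB_k=\BB$. A constant function $2$--controls $\BB_0$. Suppose that $\BB_{j-1}$ can be $2$--controlled. By iterating Lemma~\ref{lem:double}, we find a periodic $f$ which $(C+2)$--controls it. Let $\kappa$ be given by Lemma~\ref{lem:color} for $O_j$ and $C$. Let $\kappa(h)$ be the minimum of $\kappa$ on the carrier of $h$, and put $f'(h)=(\kappa(h),f(h))$, ordered lexicographically.

Let $\alpha\in\BB_j$ have length at least $C$ and be $(f',2)$--trapped at level $(c_0,c_1)$. Call an edge of $\alpha$ \emph{far} if its hyperplane $h$ is at distance greater than $3$ from $O_j$. For a far edge, $\kappa$ is constant on the union of the carriers of $B(h,2)$. This constant must be $c_0$, and so $f$ takes values $\leq c_1$ and $\geq c_1$ on $B(h,2)$.

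Any $C$ consecutive edges of $\alpha$ include a far edge. Since $\kappa=c_0$ on all far edges, $\alpha$ crosses no member of $O_j$ between two successive ones. The subpath from the first far edge to the last therefore lies in $\BB_{j-1}$. Each hyperplane it crosses is within $C$ of the hyperplane of a far edge, so it is $(f,C+2)$--trapped at level $c_1$. Its length is bounded, and it omits fewer than $2C$ edges of $\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tree}]
Let $f$ be given by Lemma~\ref{lem:control}, and let $G_0$ be a finite index subgroup preserving it. We may take its values to be $1,\dots,m$. Let $I(h)\subseteq[1,m]$ be the real interval spanned by $f(B(h,1))$. For $t\in[1,m]$, let $X_t\subseteq X$ consist of all vertices, together with the cubes all of whose hyperplanes $h$ satisfy $t\in I(h)$. Each component of $X_t$ is convex, because a geodesic crosses only hyperplanes crossed by every edge path with the same endpoints.

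Crossing hyperplanes have intersecting intervals. Hence, for each $x\in X$, the set of $t$ with $x\in X_t$ is a nonempty interval. It follows that the complex
\[\{(x,t):x\in X_t\}\subseteq X\times[1,m]\]
is homotopy equivalent to $X$. It is a graph of spaces, whose vertex spaces are the components of $X_t$ for integers $t$, and whose edge spaces are the components of $X_{t+1/2}$. The underlying graph is therefore a tree. The group $G_0$ acts on this tree cocompactly and without inversions. Each stabilizer acts cocompactly on the corresponding convex component, and so is quasiconvex.

Let $\LL'$ consist of the pairs lying in the limit set of a $G$--translate of a component of some $X_t$. It is $G$--invariant, it is closed by local finiteness, and it contains the fixed pair of every nontrivial elliptic element. If it met $\LL$, then some $X_t$ would contain a bi-infinite geodesic whose pair of endpoints lies in $\LL$. All subpaths of this geodesic would be $(f,2)$--trapped, a contradiction.
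\end{proof}

\section{Surfaces avoiding a thin set of geodesics}

From now on, $M=\HH^3/G$ is closed and oriented, and we view $\partial^2G$ as the space of geodesic lines. Call a closed invariant set $\LL$ \emph{thin} if there is a $\delta\in(0,1)$ with the following property. For every $A$, the endpoints of the members of $\LL$ passing within $A$ of a point $x$ can be covered by $O(r^{-\delta})$ discs of radius $r$ in the visual metric at $x$, uniformly in $x\in\HH^3$ and $r\in(0,1)$.

\begin{prop}\label{prop:avoid}
Let $\LL$ be thin and let $K>1$. Then $G$ has a cubulation $X$ with $\LL(X)\cap\LL=\varnothing$, in which the limit set of each hyperplane is a $K$--quasicircle that is not a round circle.
\end{prop}

We will glue the pants of Kahn and Markovic with small random shears and bends, and use the local lemma to keep every member of $\LL$ out of the resulting surfaces.

\subsection{Good pants}
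We follow the conventions of~\cite[\S2]{KW}, including those for nonprimitive closed geodesics. A pair of pants in $M$ is oriented, and each of its cuffs $\gamma$ has a complex half-length $\hl(\gamma)$. A \emph{slot} on the oriented closed geodesic $\gamma$ is a pair of pants with a chosen boundary component mapping to $\gamma$. The two seams which end on that component determine the \emph{foot} of the slot. The foot lies in a torus $N^1(\sqrt\gamma)$, which is a torsor for $\C/(\hl(\gamma)\Z+2\pi i\Z)$. The \emph{third connection} of the slot is the orthogeodesic representing the essential simple arc from the chosen component to itself. When slots $P,P'$ on $\gamma$ and its reverse are glued, the \emph{shear} is $s=\foot(P)-\foot(P')-i\pi$, which is symmetric in $P$ and $P'$.

We need two results. The first is due to Kahn--Markovic~\cite[Theorems 1.3 and 2.1]{KM}. The representations in it depend holomorphically on their half-lengths and shears~\cite[\S2.2]{KM}.

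\begin{thm}\label{thm:km}
For every $K>1$ there is an $\epsilon>0$ such that the following holds for all large $R$. A representation of a closed surface group whose coordinates along a pants decomposition satisfy $|\hl-R|<\epsilon$ and $|s-1|<\epsilon/R$ is conjugate, by a $K$--quasiconformal map of the sphere, to a Fuchsian representation with all $\hl=R$ and all $s=1$.
\end{thm}

The second is the count of connections of Kahn--Wright~\cite[\S3]{KW},~\cite{KWcount}, which follows from exponential mixing. An orthogeodesic from a closed geodesic $\gamma$ to itself has invariants $(x,y,w)$, where $x,y$ are its end vectors in the unit normal bundle of $\gamma$ and $w\in\C/2\pi i\Z$ is its complex length. Give the space of invariants the measure $e^{2\operatorname{Re}w}\,dx\,dy\,dw$, multiplied by a suitable constant depending on $M$.

\begin{thm}\label{thm:kw}
There is a $q>0$, depending only on $M$, such that the following holds for large $L$. Let $S$ be a set of invariants on which $\operatorname{Re}w\geq L$, and put $\zeta=e^{-qL}$. The number of orthogeodesics with invariants in $S$ lies between $(1-\zeta)|S^{-\zeta}|$ and $(1+\zeta)|S^{+\zeta}|$, where $S^{-\zeta}$ and $S^{+\zeta}$ are the $\zeta$--interior and the $\zeta$--neighborhood of $S$.
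\end{thm}

Fix $\LL$ and $\delta$. Decreasing $K$, we may assume $K<\min\{2-\delta,5/4\}$. Take $\epsilon$ from Theorem~\ref{thm:km}, choose $p$ with $p(2-\delta-K)\geq5$, and put
\[r=R^{-p},\qquad \omega=R^{-p-2},\qquad \ell=K\log(1/r).\]
The number $R$ will be large, and implied constants are independent of it. A closed geodesic is \emph{good} if its complex length is within $2\omega$ of $2R$. A pair of pants is \emph{good} if its half-lengths are within $\omega$ of $R$. For each good $\gamma$, tile $N^1(\sqrt\gamma)$ by a grid of $R^{O(1)}$ congruent parallelograms with sides comparable to $\omega$, called \emph{cells}.

A geodesic segment is \emph{$\LL$--like} if a lift of it lies within distance $1$ of a member of $\LL$. A slot is \emph{exceptional} if its third connection contains an $\LL$--like segment of length $R/10$.

\begin{lemma}\label{lem:pants}
There are a constant $c>0$ and, for large $R$, a nonempty finite collection $\Pi$ of good pants, closed under reversal of orientation, such that each cuff $\gamma$ of a member of $\Pi$ satisfies the following.
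\begin{enumerate}
\item The curve $\gamma$ contains no $\LL$--like segment of length $3R/2$.
\item Each cell contains the feet of $(1+O(e^{-cR}))n_\gamma$ slots from $\Pi$, where $n_\gamma\geq R^{-O(1)}e^{2R}$ is independent of the cell.
\item There are $O(R^3e^{19R/10})$ exceptional slots on $\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first count all good pants on a good curve $\gamma$ by their third connections, as in~\cite[\S3]{KW}. Write the invariants of a connection as $(x,x+d,w)$, with angles normalized to vanish for Fuchsian pants. For $d$ near $R$ and $w$ near $R+2\log 2$, the foot of the associated slot is $x+d/2$. By the right-angled hexagon formulas, the other two half-lengths are
\[\frac{d+w}2-\log2+O(e^{-R}),\qquad \hl(\gamma)+\frac{w-d}2-\log2+O(e^{-R}).\]
Let $S_Q$ be the set of invariants giving good pants with foot in the cell $Q$. The sets $S_Q$ are translates of one another in the variable $x$. Up to errors $O(e^{-R})$, each is an affine preimage of the product of $Q$ with two discs of radius $\omega$. It thus has measure at least $R^{-O(1)}e^{2R}$, and an exponentially small neighborhood of its boundary has exponentially small relative measure. Theorem~\ref{thm:kw} gives (2) for the collection of all good pants. The first length formula, applied to connections of any closed geodesic of length at least $2R$, also shows that good curves exist.

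For (3), lift an exceptional connection so that it starts in one of $O(R)$ fixed unit balls along a lift of $\gamma$. Up to bounded error, there are $O(R)$ choices for the time $t$ at which its $\LL$--like segment begins. There are then $O(e^{2t})$ unit balls in which this segment can begin, $O(e^{\delta R/10})$ in which it can end, and $O(e^{2(9R/10-t)})$ in which the connection can end. Finally, $O(R)$ lifts of $\gamma$ meet the last ball. Multiplying gives (3).

Let $\Pi$ consist of the good pants all of whose cuffs satisfy (1). Each of the other two cuffs of a slot on $\gamma$ stays boundedly close to the union of the third connection and half of $\gamma$. If such a cuff violates (1), then the offending segment follows the connection for length at least $R/4-O(1)$, and the slot is exceptional. So if $\gamma$ satisfies (1), only exceptional slots on $\gamma$ are discarded, and (2) persists. A nonexceptional slot on any good curve supplies a cuff satisfying (1), and hence $\Pi$ is nonempty.
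\end{proof}

\subsection{The random gluing}
Let
\[U=\{u\in r(\Z+i\Z): |u|\leq\epsilon/(2R),\ \operatorname{Im}u\geq\epsilon/(4R)\},\]
so that $|U|$ is comparable to $(rR)^{-2}$. Choose an orientation for each cuff $\gamma$ of $\Pi$. For $u\in U$ there is a bijection $\tau_u$, from the slots on $\gamma$ to those on its reverse, such that gluing $P$ to $\tau_uP$ produces shear $1+u+O(\omega)$. This follows from Hall's marriage theorem. Indeed, if a set of feet meets $k$ cells, then an $O(\omega)$--neighborhood of any translate of it contains $k+1$ cells or is the whole torus. Since $k\leq R^{O(1)}$, Lemma~\ref{lem:pants}(2) gives Hall's condition.

Label the three boundary components of each member of $\Pi$ by elements of $U$ in all possible ways, and take $D$ copies of each labeled pair of pants. The integer $D$ will be large compared with all other parameters. For each $\gamma$, $u$ and cell $Q$, consider the following two \emph{classes} of slots with label $u$: the copies of slots on $\gamma$ with foot in $Q$, and the copies of their images under $\tau_u$. These classes have the same size. Glue them by a uniformly random bijection, independently for each $(\gamma,u,Q)$. By Lemma~\ref{lem:pants}, the proportion of exceptional slots in any class is at most $e^{-R/20}$.

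Every outcome is a closed oriented surface, with shear $1+u+O(\omega)$ along each curve labeled $u$. By Theorem~\ref{thm:km}, its components are quasi-Fuchsian and their limit sets are $K$--quasicircles. None is round, since a round limit set would force the imaginary parts of the shears to lie in $\pi\Z$.

\subsection{Routes}
The Fuchsian surfaces with all $\hl=R$ and all $s=1$ have a common universal cover, divided by cuffs into lifts of pants, and further by seams into right-angled hexagons. We call it the \emph{model plane}. A segment of length less than $e^{-5}$ crosses $O(R)$ cuffs~\cite[\S2]{KM}, so a ball of radius $t$ meets $O(Re^t)$ cuffs. By the distortion theorem for cross-ratios, the conjugacy in Theorem~\ref{thm:km} induces a $(K,O(1))$--quasi-isometric embedding of the model plane in $\HH^3$. Fix $A=O(1)$ so that crossing geodesics of the model plane correspond to geodesics of $\HH^3$ at distance at most $A$.

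Call a geodesic or segment of the model plane \emph{tame} if it crosses at most three seams in each lift of a pair of pants. It \emph{turns back} in such a lift if it enters and leaves through lifts of the same boundary component. A \emph{route} from a hexagon $Z$ is the sequence $c_1,\dots,c_m$ of cuffs crossed by a tame segment which starts in $Z$ and never turns back. A route from $Z$ is determined by its last cuff.

The hexagons in a lift of a pair of pants form a trivalent tree, in which those along two different cuffs form lines sharing at most one edge. By tameness, a route thus determines the hexagon side in which its last cuff is crossed, up to $O(1)$ choices. It follows that a route has $O(1)$ extensions by one cuff.

A \emph{block} of a route is a portion $c_j,\dots,c_k$ in which $c_k$ is the first cuff after $c_j$ at distance at least $\ell$ from $c_j$. Everything beyond $c_{j+1}$ projects to a segment of $c_j$ of length $R+O(1)$. So, given the route up to $c_j$, the number of ways to continue it by a block, or by an initial part of a block, is at most
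\[B=O(R^2e^\ell)=O(R^2r^{-K}).\]
In particular, a block has at most $B$ steps.

A \emph{chain} is a sequence $P_0,\dots,P_m$ of labeled pants, each glued to the next along slots in paired classes, with each intermediate term using two different boundary components. We regard its terms as disjoint copies, even if some are repeated. Its \emph{weight} is the product, over its $m$ gluings, of the reciprocal of the size of the class. A chain is an incomplete surface in $M$, and the universal cover of its Fuchsian model sits in the model plane. If a route crosses lifts of its glued curves in order, then the cuffs $c_1,\dots,c_m$ correspond to geodesics $\gamma_1,\dots,\gamma_m\subset\HH^3$. We say that the route is \emph{shadowed} if some member of $\LL$ passes within $A$ of all of them.

Consider a portion $c_j,\dots,c_k$ of a route along a chain. Let $z\in\C/2\pi i\Z$ be a logarithmic coordinate on $\partial\HH^3\setminus\partial\gamma_j$, which we identify with the unit normal bundle of $\gamma_j$. Choose a seam $\sigma$ in the pair of pants following $c_j$, meeting $c_j$ within $O(R)$ of the projection of $c_{j+1}$. Write $z(\sigma)$ for the coordinate of its foot on $\gamma_j$. Choose an endpoint of $c_k$, and let $\xi$ be the corresponding endpoint of $\gamma_k$.

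\begin{lemma}\label{lem:position}
We have $z(\xi)=z(\sigma)+\Psi+O(r)$, where $\Psi$ depends only on these choices in the model plane and on the labels at $c_{j+1},\dots,c_{k-1}$.
\end{lemma}
\begin{proof}
The difference $z(\xi)-z(\sigma)$ is a holomorphic function of the half-lengths of the pants between $c_j$ and $c_k$, and of the shears at $c_{j+1},\dots,c_{k-1}$. Any values of these parameters in the polydisc of Theorem~\ref{thm:km} extend to a representation of a closed surface group as in that theorem. The resulting quasi-isometric embedding shows that the real part of our function is $O(R)$ on the whole polydisc.

Let $\Psi$ be its value when the half-lengths are exactly $R$ and the shears are exactly $1+u$, where $u$ is the relevant label. This point lies in the concentric polydisc of half the size. The actual parameters differ from it by $O(\omega)$, which is $O(R\omega)$ times the radii. By the Schwarz lemma for maps to a strip, the error is $O(R^2\omega)=O(r)$.
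\end{proof}

Fix a labeled pair of pants $P$ and a hexagon $Z$ in a lift of it. Each route from $Z$ determines a \emph{random chain} starting at $P$: whenever the route crosses a cuff, attach a uniformly random member of the class paired with the current slot. The probability of obtaining a given chain is its weight. Let $W_m$ be the sum, over routes of length $m$ from $Z$, of the probability of being shadowed, maximized over $P$ and $Z$. We put $W_0=1$.

\begin{lemma}\label{lem:decay}
For large $R$, we have $W_m\leq R^{O(1)}2^{-m/B}$ for all $m$.
\end{lemma}
\begin{proof}
At the cost of a factor $|U|$, we may suppose that the label at $c_1$ is uniformly random. Fix a route and a block $c_j,\dots,c_k$ in it. Condition on the unlabeled pants preceding $c_j$, with their gluings, and on the labels at $c_1,\dots,c_{j-1}$. Since routes do not turn back and all labelings occur equally often, the labels $u_j,\dots,u_{k-1}$ are independent and uniform. Condition further on $u_{j+1},\dots,u_{k-1}$. The foot $z(\sigma)$ differs from a foot of the preceding pair of pants by $1+u_j+i\pi+O(\omega)$, up to a fixed sign. Lemma~\ref{lem:position} gives
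\[z(\xi)=z_0\pm u_j+O(r),\]
where $z_0$ is determined by the conditioning. Let $x\in\gamma_j$ be the base point of the normal vector $z_0$.

Suppose that $\beta\in\LL$ passes within $A$ of both $\gamma_j$ and $\gamma_k$. These geodesics are at distance at least $\ell/K-O(1)=\log(1/r)-O(1)$, and their common perpendicular starts within $O(1)$ of $x$. So $\beta$ passes within $O(1)$ of $x$, and has an endpoint at visual distance $O(r)$ from $\xi$. Near $z_0$, the visual metric at $x$ is uniformly comparable to $|dz|$. Thinness now confines $u_j$ to $O(r^{-\delta})$ discs of radius $O(r)$. This has probability $O(r^{-\delta}/|U|)=O(R^2r^{2-\delta})$.

Summing over all blocks beginning at $c_j$, we get at most
\[O(BR^2r^{2-\delta})=O(R^4r^{2-\delta-K})=O(1/R),\]
which is less than $1/2$ for large $R$.

Now divide a route into successive blocks, starting at $c_1$, followed by an incomplete block. The event just estimated for one block is determined by the data on which we condition for the next, so the estimates multiply. There are $O(1)$ choices for $c_1$, at least $m/B-2$ complete blocks, and at most $B$ choices for the incomplete block. Summing over the number of complete blocks proves the lemma.
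\end{proof}

\subsection{Choosing the gluing}
We use the lopsided local lemma of Erd\H{o}s--Spencer~\cite{ES} in its form for random bijections~\cite{LS,HS}. Consider independent uniformly random bijections between disjoint finite sets, and finitely many events, each of which prescribes at most $N$ matched pairs. If, for each element, the probabilities of the events involving it sum to at most $1/(8N)$, then some outcome avoids all of the events. (Apply the usual criterion with the number $2\Pr(E)$ assigned to each event $E$.)

\begin{lemma}\label{lem:gluing}
For large $R$ and $D$, there is a gluing for which no member of $\LL$ has both endpoints in the limit set of a component.
\end{lemma}
\begin{proof}
Put $N=\lceil RB\rceil$, which is $R^{O(1)}$. Call a chain \emph{dangerous} if its terms are distinct and some route along it is shadowed. We forbid the occurrence of each of the following:
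\begin{enumerate}
\item[(a)] a cycle of length at most $N$ in the graph dual to the pants decomposition;
\item[(b)] a dangerous chain with $N$ gluings;
\item[(c)] a dangerous chain with between $1$ and $N$ gluings, in which the slots used by the first and last terms are both exceptional.
\end{enumerate}
Fix a labeled pair of pants $P$. The events (a) involving $P$ have total probability tending to $0$ as $D\to\infty$. For large $D$, the probability of an event (b) or (c) is at most twice the weight of its chain.

Suppose a dangerous chain contains $P$. The segment defining its shadowed route visits a hexagon in the lift of $P$, and there are two such hexagons up to deck transformations. Cutting there produces two chains starting at $P$, each with a shadowed route, and the weight is the product of their weights. So the dangerous chains through $P$ with $m$ gluings have total weight at most
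\[2\sum_{j=0}^mW_jW_{m-j}\leq R^{O(1)}(m+1)2^{-m/B}.\]
The events (b) thus contribute at most $R^{O(1)}2^{-R}$. In case (c), at least one of the two chains has a gluing and ends with an exceptional slot. Whether a route is shadowed does not depend on the last slot attached, so we gain a factor $e^{-R/20}$. These events contribute at most $R^{O(1)}e^{-R/20}$. The total is less than $1/(8N)$, and we choose a gluing avoiding (a), (b) and (c).

Suppose that $\beta\in\LL$ has both endpoints in the limit set of a component, and let $\beta_0$ be the corresponding geodesic of the model plane. The hexagons are uniformly close to tripods with legs of length $R/2$, which end at the seams. A geodesic crossing four seams in one lift of a pair of pants therefore stays boundedly close to a cuff for length $2R-O(1)$. As $K<5/4$, Lemma~\ref{lem:pants}(1) implies that $\beta_0$ is tame and is not a cuff. It follows that $\beta_0$ crosses a bi-infinite sequence of cuffs, and $\beta$ passes within $A$ of each of the corresponding geodesics.

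If $\beta_0$ turns back at a slot, then it crosses the seam joining the other two boundary components, since the complement of that seam is an annulus. It passes boundedly close to the centers of both hexagons adjacent to that seam, and hence to both ends of a lift of the third connection. The same is then true of $\beta$, and so the slot is exceptional.

Because (a) is excluded, any stretch of $\beta_0$ which crosses at most $N$ cuffs without turning back gives a dangerous chain. Either there is such a stretch with $N$ crossings, or two successive turns back are separated by fewer than $N$ crossings. These possibilities give (b) and (c) respectively, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:avoid}]
Let $\mathcal S$ consist of the $G$--translates of the limit sets given by Lemma~\ref{lem:gluing}. By Theorem~\ref{thm:bw}, it suffices to show that $\mathcal S$ separates every pair of points when $K$ is close enough to $1$ and $R$ is large enough.

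Let $\gamma$ be a lift of a cuff of $\Pi$. The feet on $\gamma$ are $O(\omega)$--dense. By Lemma~\ref{lem:position} for two adjacent cuffs, every value of the coordinate $z$ is within $O(r)$ of a member of $\mathcal S$ passing through the endpoints of $\gamma$.

Suppose that for a sequence of choices with $K\to1$ and $R\to\infty$, the endpoints of some geodesic $\beta_j$ are not separated. Let $\gamma_j$ be a lift of a cuff for the $j$th choice. Translating each by $G$ and passing to a subsequence, we may assume that $\beta_j\to\beta$ and $\gamma_j\to\gamma$. Since $G$ is Zariski dense in the real algebraic group $\mathrm{PSL}_2(\C)$, there is a $g\in G$ for which the endpoints of $\gamma$ and $g\beta$ do not lie on a common circle. Some round circle through the endpoints of $\gamma$ then separates those of $g\beta$. By the previous paragraph and compactness of normalized quasiconformal maps, this circle is a uniform limit of members of the families $\mathcal S$. These members separate the endpoints of $g\beta_j$ for large $j$, a contradiction.
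\end{proof}

\section{Three cubulations of a closed hyperbolic \texorpdfstring{$3$}{3}--manifold}

It remains to see that two suitable cubulations have a thin set of geodesics in common.

\begin{lemma}\label{lem:porous}
Let $H$ be a quasi-Fuchsian closed surface group whose limit set $\Lambda$ is not round. There are $K>1$ and $\delta<1$ such that the intersection of $\Lambda$ with any $K$--quasicircle has upper box dimension less than $\delta$.
\end{lemma}
\begin{proof}
First, $\Lambda$ contains no round arc. Otherwise, the powers of an element of $H$ with repelling fixed point inside the arc would expand it to nested round arcs exhausting $\Lambda$ minus a point.

We claim that there is an $\eta>0$ such that, for every $(1+\eta)$--quasiconformal map $\psi$ of the sphere, each bounded interval $I\subset\R$ has a subinterval of length $\eta|I|$ missing $\psi^{-1}(\Lambda)$. If not, rescaling gives $(1+1/j)$--quasiconformal maps $\psi_j$ such that $\psi_j^{-1}(\Lambda)$ meets every subinterval of $[0,1]$ of length $1/j$. Choose points of these sets converging to $0$, $1/2$ and $1$. Since $H$ acts cocompactly on distinct triples in $\Lambda$, we may compose with elements of $H$ and assume that their images converge to three distinct points. A subsequence of $\psi_j$ then converges to a M\"obius map taking $[0,1]$ into $\Lambda$, which is impossible.

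By the claim, $\psi^{-1}(\Lambda)\cap[-1,1]$ is uniformly porous, so its upper box dimension is at most some $d<1$ depending only on $\eta$. The same applies to $\psi$ precomposed with $x\mapsto-1/x$. Since $K$--quasiconformal maps are H\"older with exponent $1/K$, it suffices to choose $K\leq1+\eta$ and $\delta$ with $Kd<\delta<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The arithmetic case follows from Lemma~\ref{lem:arithmetic} and Theorem~\ref{thm:criterion}. Suppose $n=3$, and pass to an orientable cover.

Apply Proposition~\ref{prop:avoid} with $\LL=\varnothing$ to obtain a cubulation $X_1$. Its hyperplanes fall into finitely many orbits, so we may choose $K$ and $\delta$ for which Lemma~\ref{lem:porous} applies to all of their limit sets. Apply Proposition~\ref{prop:avoid} again, with $\LL=\varnothing$ and this $K$, to obtain $X_2$.

The set $\LL=\LL(X_1)\cap\LL(X_2)$ is thin. Indeed, it suffices to consider points $x$ in a compact fundamental domain. The members of $\LL$ passing within $A$ of this domain have their endpoints in finitely many sets $\Lambda_1\cap\Lambda_2$, where $\Lambda_i$ is the limit set of a hyperplane of $X_i$. Each of these sets has upper box dimension less than $\delta$.

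A third application of Proposition~\ref{prop:avoid} gives a cubulation $X_3$ with $\LL(X_1)\cap\LL(X_2)\cap\LL(X_3)=\varnothing$, and Theorem~\ref{thm:criterion} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cover}]
Take an orientable cover as in Theorem~\ref{thm:main}. It is homotopy equivalent to the cube complex in (3), since both are aspherical, and this forces the dimension to be exactly three. Each of the trees $T_1,T_2,T_3$ in the proof of Theorem~\ref{thm:criterion} has a dual embedded incompressible surface, obtained in the usual way from the preimage of the edge midpoints under an equivariant map. A loop that can be homotoped off the $i$th surface is elliptic in $T_i$, and no nontrivial element is elliptic in all three trees.
\end{proof}

\section*{AI disclosure}
This paper, including its proofs, was produced by an AI system, with~\cite{Koberda} as the starting point.

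\end{document}
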